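\documentclass[twoside,11pt]{article}

\usepackage{amsmath, mathtools, amssymb, amsthm}
\usepackage{microtype, natbib, array, fullpage}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Rpr}{R_{\mathrm{pr}}}
\newcommand{\Rls}{R_{\mathrm{LS}}}
\newcommand{\hw}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
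\newcommand{\ip}[2]{\langle #1,#2\rangle}

\allowdisplaybreaks

\begin{document}

\begin{center}
{\LARGE The minimax regret and the optimality of the LSE\\[1ex] under a misspecified convex constraint}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Gaussian sequence model $Y=\mu+\sigma\xi$ with a closed convex constraint $K\subset\RR^n$ that need not contain $\mu$. An estimator is judged by its regret, the amount by which its risk exceeds $\dist^2(\mu,K)$. Among estimators with values in $K$, we show that the least squares estimator (LSE) is minimax for every $K$, up to a factor $2+\sqrt2$. Our main result gives the minimax regret among all estimators, for every $K$ and every level of misspecification, up to absolute constants and an additive $\sigma^2$. The rate is the fixed point of a new functional, the hidden width. It is obtained from the local Gaussian width by replacing the Gaussian vector with the worst random vector whose inner product with an independent copy has a small exponential moment. The characterization extends to star-shaped sets, and to agnostic regression over any bounded star-shaped class with a known random design. We compute the rate for hyperrectangles, ellipsoids, $\ell_p$ balls and H\"older classes. For the last of these, misspecification is free up to entropy exponent $4$, well past the Donsker threshold $2$.
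\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $Y=\mu+\sigma\xi$, where $\xi\sim\cN(0,\II_n)$ and $\sigma>0$ is known, and let $K\subset\RR^n$ be a known closed convex set. The least squares estimator (LSE) $\hat\mu=\Pi_KY$ is the point of $K$ nearest to $Y$. When $\mu\in K$, the minimax risk is known for every $K$ \citep{neykov2022}, and \citet{prasadan2024} give necessary and sufficient conditions for the LSE to attain it. Often it does not. Their counterexamples include pyramids, ellipsoids and $\ell_p$ balls.

Both results assume that the constraint is exactly true. In practice a shape or smoothness constraint is a working approximation, and the usual measure of performance is then the \emph{regret}
\begin{align}\label{eq:regret}
\Reg(\tilde\mu,\mu):=\EE_\mu\|\tilde\mu-\mu\|^2-\dist^2(\mu,K),\qquad \mu\in\RR^n .
\end{align}
A bound on \eqref{eq:regret} is an oracle inequality with leading constant one. Many such inequalities are known, but there has been no general way to tell whether one of them is optimal for a given $K$. This paper finds the minimax regret for every convex set, and so determines when the LSE is optimal under misspecification.

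The answer depends on whether the estimator must be \emph{proper}, that is, take its values in $K$. Among proper estimators the LSE is always optimal (Theorem \ref{thm:proper}). Estimators that may leave $K$ can be polynomially better. Their optimal rate is governed by a new quantity, the hidden width (Theorem \ref{thm:main}), and it cannot be read off from the minimax risk and the local Gaussian width (Remark \ref{rem:new}). Table \ref{tab:1} shows the three problems side by side. Theorem \ref{thm:random} carries the characterization over to statistical learning with the square loss.

\begin{table}[t]
\renewcommand{\arraystretch}{1.3}
\caption{Three minimax problems for a convex set $K$.}\label{tab:1}
\centering
\begin{tabular}{l|l|l|l|l}
\hline
Mean & Estimator & Value & Governed by & LSE optimal \\ \hline
$\mu\in K$ & any & $R_0$ & local entropy \citep{neykov2022} & sometimes \\
$\mu\in\RR^n$ & any & $R_\infty$ & hidden width (Theorem \ref{thm:main}) & sometimes \\
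$\mu\in\RR^n$ & proper & $\Rpr$ & Gaussian width (Theorem \ref{thm:proper}) & always \\ \hline
\end{tabular}
\end{table}

\subsection{Related Literature}

In the well-specified model, \citet{chatterjee2014} describes the risk of the LSE at each point, and \citet{neykov2022} shows that local entropy determines the minimax rate. The latter paper raises misspecification in its discussion. Work following \citet{prasadan2024} has treated $\ell_p$ balls \citep{aolaritei2025}, the relation between projections and Gaussian width \citep{pathak2026}, and efficient estimation on special classes of bodies \citep{neykov2025}.

Upper bounds on the regret of the LSE in terms of localized widths are due to \citet{bellec2018} and, for random design, to \citet{liang2015}. The upper bound in Theorem \ref{thm:proper} is of this known type. For linear objectives, \citet{yang2026} show that the Gaussian width gives the minimax regret of feasible decisions, which is the closest analogue of the lower bound in that theorem.

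For unrestricted estimators, \citet{nemirovski2000} and \citet{tsybakov2003} find optimal rates of aggregation for the worst dictionary of a given size, and \citet{mendelson2019} gives general upper bounds. The work closest to our main result is \citet{rakhlin2017}. For $N$ samples and a class whose entropy grows like $\eps^{-p}$, they bound the regret by $N^{-2/(2+p)}$ if $p<2$ and by $N^{-1/p}$ if $p>2$, and they show that the regret can be of larger order than the risk. These results concern the worst class with a given entropy. We are not aware of matching bounds for each individual class. Related questions for the logarithmic loss are studied by \citet{feder2021} and \citet{mourtada2023}.

We borrow several tools. The exponential moment of the overlap is the quantity in the second moment method for testing \citep{ingster2003}; see \citet{abdalla2026} for a recent geometric study. Following the posterior as the data accumulate is stochastic localization \citep{eldan2013}. Lemma \ref{lem:witness} combines the equilibrium measure of potential theory with the space of entire functions of \citet{bargmann1961}. Its discrete version uses reverse hypercontractivity \citep{borell1982,mossel2013}, which \citet{liu2020} applied to prove converses in information theory.

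\subsection{Notation and Definitions}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\asymp b$ if also $b\lesssim a$. Subscripts on these symbols show what else the constants may depend on. The ball $B(\nu,\eps)$ is closed and Euclidean. A set $K$ is \emph{star-shaped} about $o\in K$ if it contains the segment from $o$ to each of its points.

For $\Delta\in[0,\infty]$ let $K_\Delta=\{\mu:\dist(\mu,K)\le\Delta\}$ and
\[
R_\Delta=R_\Delta(\sigma):=\inf_{\tilde\mu}\sup_{\mu\in K_\Delta}\Reg(\tilde\mu,\mu).
\]
Thus $R_0$ is the minimax risk and $R_\infty$ is the minimax regret. The estimator $Y$ shows that $R_\Delta\le n\sigma^2$. We write $\Rpr$ for the version of $R_\infty$ in which $\tilde\mu$ must be proper, and $\Rls=\sup_{\mu\in\RR^n}\Reg(\hat\mu,\mu)$.

For $\nu\in K$ and $m\in\RR^n$ put
\begin{align*}
h_{\nu,\eps}(z)&:=\sup_{\theta\in K\cap B(\nu,\eps)}\ip{z}{\theta-\nu},\\
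G_m(z)&:=\|z\|^2-\dist^2(m+z,K)=\sup_{\theta\in K}\big\{2\ip{z}{\theta-m}-\|\theta-m\|^2\big\}.
\end{align*}
So $G_m(\mu-m)$ is the regret of the constant estimator $m$, and $G_\nu\ge 2h_{\nu,\eps}-\eps^2$.

\begin{definition}[Local Gaussian Width]
Let $w_\nu(\eps)=\EE h_{\nu,\eps}(\xi)$. As in \citet[Proposition 2.4]{prasadan2024}, set
$\overline\eps=\sup\{\eps\ge0:\ 2\sigma\sup_{\nu\in K}w_\nu(\eps)\ge\eps^2\}$.
\end{definition}

For a random vector $Z$ with an independent copy $Z'$, write
\[
\Lambda(Z):=\log\EE e^{\ip{Z}{Z'}} .
\]

\begin{definition}[Local Hidden Width]\label{def:hidden}
For $\nu\in K$ let
\[
\hw_{\nu,\Delta}(\eps):=\sup\big\{\EE h_{\nu,\eps}(Z):\ \Lambda(Z)\le\eps^2/\sigma^2,\ \ \nu+\sigma Z\in K_\Delta\big\},
\]
where $Z$ ranges over finitely supported random vectors. Given a constant $L\ge3$, set
\[
\eps^\circ_\Delta:=\sup\big\{\eps\ge0:\ \sigma\sup_{\nu\in K}\hw_{\nu,\Delta}(\eps)\ge L\eps^2\big\}.
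\]
We take $L=3$ unless stated otherwise.
\end{definition}

The quantity $e^{\Lambda(Z)}-1$ is the $\chi^2$ divergence of $Z+\xi$ from $\xi$, so a vector with small $\Lambda(Z)$ is hidden by the noise. The definition itself involves no noise and no posterior. It maximizes a linear function of the law of $Z$ under one quadratic constraint, and for $\Delta=\infty$ the support of $Z$ is unrestricted.

We will use three standard facts. The \emph{Bayes regret} of a prior is the least average of \eqref{eq:regret} under that prior.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] The Bayes regret of the prior $\mu=m+Z$ equals $\EE G_m(Z)-\EE\|\EE[Z\mid Y]\|^2$.
\item[(ii)] For any nonempty $M\subset\RR^n$, some estimator has regret on $M$ at most the supremum of the Bayes regrets of finitely supported priors on $M$.
\item[(iii)] If $K$ is star-shaped and $c\ge1$, then $R_\Delta(\sigma)\le R_\Delta(c\sigma)\le c^2R_\Delta(\sigma)$.
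\end{enumerate}
\end{lemma}

\subsection{Organization}

Section \ref{sec:main} treats proper estimators, then general estimators, then random design. Section \ref{sec:examples} gives examples in which the LSE is optimal and examples in which it is not. Section \ref{sec:discussion} lists what remains open. The longer proofs are in the appendices.

\section{Main Results}\label{sec:main}

\subsection{Optimality of the LSE among proper estimators}

\begin{theorem}\label{thm:proper}
Let $K$ be closed and convex, and let $\Gamma=\sup_{\nu\in K}\EE G_\nu(\sigma\xi)$. Then
\[
\frac{\Gamma}{2+\sqrt2}\le\Rpr\le\Rls\le\Gamma
\qquad\text{and}\qquad
\frac{\overline\eps^2}{4}\le\Gamma\le3\overline\eps^2 .
\]
\end{theorem}

\begin{proof}
Rescale so that $\sigma=1$. Given $\mu$, let $\nu=\Pi_K\mu$. Since $\hat\mu$ is a projection, $\|Y-\nu\|^2\ge\|Y-\hat\mu\|^2+\|\hat\mu-\nu\|^2$. Expanding the squares gives
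\[
\|\hat\mu-\mu\|^2-\|\nu-\mu\|^2\le2\ip{\xi}{\hat\mu-\nu}-\|\hat\mu-\nu\|^2\le G_\nu(\xi).
\]
Hence $\Rls\le\Gamma$.

For the lower bound fix $\nu\in K$ and draw $\mu\sim\cN(\nu,\II_n)$. The posterior mean $m$ has law $\cN(\nu,\II_n/2)$. A proper estimator has average risk at least $\EE\|\mu-m\|^2+\EE\dist^2(m,K)$, and $\EE\|\mu-m\|^2=\EE\|\mu-\nu\|^2-\EE\|m-\nu\|^2$. Its average regret is therefore at least
\[
\EE G_\nu(\xi)-\EE G_\nu(\xi/\sqrt2)\ge(1-1/\sqrt2)\,\EE G_\nu(\xi),
\]
because $G_\nu$ is convex and $G_\nu(0)=0$.

It remains to compare $\Gamma$ with $\overline\eps^2$. Convexity of $K$ gives $h_{\nu,\eps/2}\ge h_{\nu,\eps}/2$. So $2\sup_\nu w_\nu(\eps)\ge\eps^2$ implies $\Gamma\ge\sup_\nu w_\nu(\eps)-\eps^2/4\ge\eps^2/4$. Now let $\eps>\overline\eps$ and $h=h_{\nu,\eps}(\xi)$, so that $\EE h<\eps^2/2$. If $\theta\in K$ and $\|\theta-\nu\|=r>\eps$, then $\ip{\xi}{\theta-\nu}\le rh/\eps$. Hence $G_\nu(\xi)\le2h+h^2/\eps^2$. Let $\ell$ be the largest distance from $\nu$ to a point of $K\cap B(\nu,\eps)$. Then $h$ is $\ell$-Lipschitz in $\xi$ and $\EE h\ge\ell/\sqrt{2\pi}$. The Gaussian Poincar\'e inequality gives $\EE h^2\le(1+2\pi)(\EE h)^2$, and so $\EE G_\nu(\xi)\le3\eps^2$.
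\end{proof}

\citet{prasadan2024} bound the well-specified risk of the LSE by $\overline\eps^2$, and show that this bound can be very loose. Theorem \ref{thm:proper} identifies the problem for which it is exact. For that problem, projection is an optimal algorithm on every convex set.

\subsection{Characterization of the minimax regret}

We now allow all estimators. The following is our main result.

\begin{theorem}\label{thm:main}
Let $L\ge3$. Suppose that $K$ is closed and convex and $\Delta\in[0,\infty]$, or that $K$ is closed and star-shaped and $\Delta=\infty$. Then, for an absolute constant $C$,
\[
(\eps^\circ_\Delta)^2\le R_\Delta\le CL^4\big[(\eps^\circ_\Delta)^2\vee\sigma^2\big].
\]
If $K$ contains a segment of length $\sigma$, then $\eps^\circ_\Delta\ge\sigma/L^2$, and hence $R_\Delta\asymp_L(\eps^\circ_\Delta)^2$.
\end{theorem}

At $\Delta=0$ this is another expression for the rate of \citet{neykov2022}. As $\Delta$ grows it traces the whole cost of misspecification.

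The lower bound is a short Bayesian calculation. The upper bound is a contraction argument. Suppose that a current estimate $m$ has regret far above $(\eps^\circ_\Delta)^2$. Then the residual $\mu-m$ is strongly correlated with a local piece of $K$, and by the definition of $\eps^\circ_\Delta$ it cannot be hidden. We show that fresh data then remove a fixed fraction of the regret. Repeating this step on geometrically growing shares of the data loses only a constant factor.

\begin{corollary}\label{cor:lse}
If $K$ is closed and convex and contains a segment of length $\sigma$, then $\Rls/R_\infty\asymp(\overline\eps/\eps^\circ_\infty)^2$. In particular, the LSE has minimax regret among all estimators, up to constants, if and only if $\overline\eps\lesssim\eps^\circ_\infty$.
\end{corollary}

This is immediate from Theorems \ref{thm:proper} and \ref{thm:main}. Next, the level of misspecification need not be known.

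\begin{corollary}\label{cor:adapt}
Let $K$ be closed and convex. There is one estimator $\tilde\mu$ such that, for every $\mu\in\RR^n$ and with $\Delta=\dist(\mu,K)$,
\[
\Reg(\tilde\mu,\mu)\le16\,(R_\Delta\vee\sigma^2)\lesssim(\eps^\circ_\Delta)^2\vee\sigma^2 .
\]
\end{corollary}

The minimax risk also forces a lower bound on the regret, through its values at smaller noise levels.

\begin{proposition}\label{prop:twothirds}
If $K$ is closed and star-shaped and $0<\sigma'\le\sigma$, then
$R_\infty(\sigma)\ge\frac15(\sigma/\sigma')^{2/3}R_0(\sigma')$.
\end{proposition}

\begin{remark}
An entropy exponent $p$ corresponds to $R_0(\sigma)\asymp\sigma^{4/(2+p)}$ over a range of noise levels, and $4/(2+p)<2/3$ exactly when $p>4$. So when $p>4$, misspecification has a polynomial price on \emph{every} such set. The ellipsoids of Section \ref{sec:qco} show that the threshold $4$ cannot be lowered.
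\end{remark}

\subsection{Regression with random design}

Let $P$ be a known distribution on a space $\mathcal X$. In this subsection norms and inner products are those of $L^2(P)$, and $K$ is a closed star-shaped class of functions from $\mathcal X$ to $[-1,1]$. We observe $N$ independent copies of $(X,Y)$, where $X\sim P$ and $|Y|\le2$. Nothing else is assumed about $Y$. With $\mu(x)=\EE[Y\mid X=x]$, the excess risk of an estimator $\tilde f$ is
\[
\EE\big(Y-\tilde f(X)\big)^2-\inf_{f\in K}\EE\big(Y-f(X)\big)^2=\EE\|\tilde f-\mu\|^2-\dist^2(\mu,K).
\]
Let $R^{(N)}$ be its minimax value over all estimators and all conditional laws of $Y$. Define
\begin{align*}
\hw^{(N)}_\nu(\eps)&:=\sup\big\{\EE h_{\nu,\eps}(Z):\ \Lambda(\sqrt NZ)\le N\eps^2,\ \ \|Z\|_\infty\le1\big\},\\
\eps_N&:=\sup\big\{\eps\ge0:\ \sup_{\nu\in K}\hw^{(N)}_\nu(\eps)\ge L\eps^2\big\},
\end{align*}
where $Z$ ranges over finitely supported random elements of $L^2(P)$.

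\begin{theorem}\label{thm:random}
For every such $P$ and $K$, every $N\ge1$ and every $L\ge3$,
\[
\eps_N^2\le R^{(N)}\le CL^4\big[\eps_N^2\vee N^{-1}\big],
\]
where $C$ is an absolute constant.
\end{theorem}

\section{Examples}\label{sec:examples}

We take $\sigma=1$ unless stated otherwise. The general case follows by rescaling.

\subsection{Examples with optimal LSE}

\subsubsection{Sets on which the width bound is tight}

For every convex set, $R_0\le R_\infty\le\Rls\le3\overline\eps^2$. So if $\overline\eps^2\lesssim R_0$, all the rates agree and the LSE is optimal in each sense. A $k$-dimensional subspace is the simplest case, with $\overline\eps^2\le4k$ and $R_0=k$.

\subsubsection{The \texorpdfstring{$\ell_1$}{l1} ball}\label{sec:l1}

The LSE can also be optimal when the regret far exceeds the risk. Let $K$ be the unit $\ell_1$ ball, with $\log n\ge9$. Then $R_0\asymp1$, and $\Gamma\le2\EE\|\xi\|_\infty\lesssim\sqrt{\log n}$. Let $Z$ be uniform on the $2n$ points $\pm\sqrt{\log n}\,e_i$, so that
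\[
e^{\Lambda(Z)}=1+\frac{\cosh(\log n)-1}{n}\le\frac32 .
\]
With $\eps^2=\sqrt{\log n}/3\ge1$ we have $h_{0,\eps}(Z)=3\eps^2$. Hence $R_\infty\asymp\Rls\asymp\sqrt{\log n}$.

\subsection{Examples with suboptimal LSE}

\subsubsection{Hyperrectangles, ellipsoids and \texorpdfstring{$\ell_p$ balls for $p\ge2$}{lp balls for p at least 2}}\label{sec:qco}

Suppose that $K$ is compact, convex and invariant under sign changes, and that $\{(\theta_1^2,\dots,\theta_n^2):\theta\in K\}$ is convex. This covers all the sets in the heading. Put
\[
\Psi_q=\max_{\theta\in K}\sum_{i=1}^n\min(1,|\theta_i|^q).
\]
\citet{donoho1990} prove that $R_0\asymp\Psi_2$. Their hardest-rectangle argument adapts to the other two problems, and here linear estimators give the upper bound directly.

\begin{lemma}\label{lem:qco}
For such sets, $R_\infty\asymp\Psi_{4/3}$ and $\Rls\asymp\Psi_1$.
\end{lemma}

For the cube $[-a,a]^n$ with $a\le1$, the three rates are $na^2$, $na^{4/3}$ and $na$. So the LSE, which is optimal on every hyperrectangle in the well-specified model, is suboptimal under misspecification.

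For the ellipsoid $\sum_{i\le n}i^{2\alpha}\theta_i^2\le1$ and $\sigma=n^{-1/2}$, H\"older's inequality evaluates $\Psi_q$. For $\alpha\notin\{1/4,1/2\}$ it gives
\[
R_0\asymp_\alpha n^{-\frac{2\alpha}{2\alpha+1}},\qquad
R_\infty\asymp_\alpha n^{-\frac{2\alpha}{2\alpha+1}}\vee n^{-\frac{4\alpha}3},\qquad
\Rls\asymp_\alpha n^{-\frac{2\alpha}{2\alpha+1}}\vee n^{-\alpha}.
\]
When $1/4<\alpha<1/2$, an oracle inequality with leading constant one holds at the well-specified minimax rate, but no proper estimator satisfies it.

\begin{remark}\label{rem:new}
The unit Euclidean ball of $\RR^k$ and the unit $\ell_1$ ball of dimension $\lceil e^k\rceil$ both have $R_0\asymp1$ and $\overline\eps^2\asymp\sqrt k$. Their minimax regrets are of order $k^{1/3}$ and $k^{1/2}$. So $R_0$ and $\overline\eps$ do not determine $R_\infty$.
\end{remark}

\subsubsection{\texorpdfstring{$\ell_p$ balls for $p\in(1,2)$}{lp balls for p between 1 and 2}}

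For these sets we use Theorem \ref{thm:main}. Upper bounds on the hidden width start from the following fact.

\begin{lemma}\label{lem:quad}
If $\Lambda(Z)\le\lambda$ and $\Pi$ is an orthogonal projection of rank $M$, then $\EE\|\Pi Z\|^2\le4\lambda+3\sqrt{M\lambda}$.
\end{lemma}

For the ball of any symmetric norm, the hidden width reduces to a deterministic optimization.

\begin{lemma}\label{lem:sym}
Let $K$ be closed, convex, and invariant under sign changes and permutations of the coordinates. For $1\le\lambda\le n$ let
\[
\omega(\lambda)=\sup\Big\{\ip z\theta:\ \theta\in K,\ \ \|\theta\|^2\le\lambda,\ \ \sum_{i=1}^n(e^{z_i^2}-1)\le\sqrt{n\lambda}\Big\}.
\]
Then $\omega(\lambda)\le\sup_{\nu\in K}\hw_{\nu,\infty}(\sqrt\lambda)\le C(\omega(\lambda)+\lambda)$ for an absolute constant $C$.
\end{lemma}

\begin{corollary}\label{cor:lp}
Let $K$ be the $\ell_p$ ball of radius $r\ge1$, where $1<p<2$. Then
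\[
R_\infty\asymp_p n\wedge r^{\frac{2p}{p+1}}n^{\frac{p-1}{p+1}},\qquad\quad \Rls\asymp_p n\wedge rn^{1-\frac1p}.
\]
\end{corollary}

Up to logarithmic factors, $R_0$ is $n\wedge r^p$ \citep{donoho1994}. The case in which \citet{prasadan2024} prove that the LSE is suboptimal rescales to $r=n^{1-1/p}$. There $R_0$, $R_\infty$ and $\Rls$ grow with the three different exponents
\[
p-1<\frac{3(p-1)}{p+1}<\frac{2(p-1)}p .
\]

\subsection{H\"older classes with random design}

Let $P$ be uniform on $[0,1]^D$. For $0<\beta\le1$, let $K$ be the class of functions with $|f|\le1$ and $|f(x)-f(y)|\le\|x-y\|_\infty^\beta$. Put $\alpha=\beta/D$, so that the entropy exponent is $p=1/\alpha$.

\begin{corollary}\label{cor:holder}
For all large $N$,
\[
R^{(N)}\asymp_{D,\beta}\begin{cases}N^{-2\alpha/(2\alpha+1)},&\alpha>1/4,\\ N^{-\alpha/(1-\alpha)},&\alpha<1/4.\end{cases}
\]
\end{corollary}

For Lipschitz functions the rate is $N^{-2/(2+D)}$ when $D\le3$ and $N^{-1/(D-1)}$ when $D\ge5$. A hypercube lower bound with the exponent $1/(p-1)$ already appears in \citet{rakhlin2017}, so the new part is the upper bound. For $\alpha<1/2$ it improves polynomially on their rate $N^{-\alpha}$. Their bound, unlike ours, does not require knowledge of $P$.

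\section{Discussion}\label{sec:discussion}

The three minimax problems of Table \ref{tab:1} now each have a characterization that holds for every convex set. Under misspecification the LSE cannot be improved by more than a constant factor without leaving $K$. What can be gained by leaving $K$ is the gap between the Gaussian width and the hidden width.

Our results have limits. The optimal estimators in Theorems \ref{thm:main} and \ref{thm:random} come from a minimax theorem. They are not explicit, and we make no claim that they can be computed efficiently. The bounds do not resolve regrets below the parametric level $\sigma^2$ or $1/N$. Theorem \ref{thm:random} assumes a known design distribution. It would be interesting to find the price of not knowing it, and to treat classes that are not star-shaped.

\appendix

\section{Proofs for Section \ref{sec:intro}}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
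(i) The posterior mean minimizes the average risk, and its average risk is $\EE\|Z\|^2-\EE\|\EE[Z\mid Y]\|^2$. Subtract $\EE\dist^2(m+Z,K)$.

(ii) Let $\rho$ be the supremum, and fix $\mu_0\in M$. For a finite set $F\subset M$ containing $\mu_0$ and for $\delta>0$, consider the estimators with regret at most $\rho+\delta$ on $F$. By the minimax theorem for finite parameter sets, such estimators exist. They form a bounded convex subset of $L^2(\cN(\mu_0,\sigma^2\II_n);\RR^n)$, which is closed by Fatou's lemma and hence weakly compact. As $F$ and $\delta$ vary, these sets have the finite intersection property. Any point of their intersection is the required estimator.

(iii) The first inequality holds because one can add noise. For the second, let $K$ be star-shaped about $0$, so that $\dist(\mu/c,K)\le\dist(\mu,K)/c$. If $f$ has regret at most $\rho$ on $K_\Delta$ at noise level $\sigma$, then $y\mapsto cf(y/c)$ has regret at most $c^2\rho$ on $K_\Delta$ at noise level $c\sigma$.
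\end{proof}

\section{Proofs for Section \ref{sec:main}}

We use two classical facts. The first is the entropy inequality
\begin{align}\label{eq:dv}
\int f\,dQ\le\KL(Q\|Q_0)+\log\int e^f\,dQ_0 .
\end{align}
For the second, let $Z$ be finitely supported and let $B_t$ be an independent Brownian motion. Write $D_s(Z)$ for the Kullback--Leibler divergence of the law of $sZ+B_s$ from the law of $B_s$. By \citet{duncan1970} and by Jensen's inequality, respectively,
\begin{align}\label{eq:duncan}
D_s(Z)=\frac12\int_0^s\EE\big\|\EE[Z\mid tZ+B_t]\big\|^2dt,\qquad D_1(Z)\le\Lambda(Z).
\end{align}
The integrand is non-decreasing in $t$.

Given a finitely supported prior for $\mu$, we let $m_t$ be the posterior mean of $\mu$ after observing $(u\mu+B_u)_{u\le t}$. Then
\[
V(t):=\EE\|\mu-m_t\|^2-\EE\dist^2(\mu,K)=\EE G_{m_t}(\mu-m_t)
\]
is the Bayes regret at noise level $t^{-1/2}$. Since $m_t$ is a martingale, $\EE\|m_{t+s}-m_t\|^2=V(t)-V(t+s)$.

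\subsection{Two lemmas}

The first lemma applies to a finite set that carries no hidden vector. It produces one likelihood ratio that is large at every point of the set.

\begin{lemma}\label{lem:witness}
\begin{enumerate}
\item[(i)] Let $S\subset\RR^n$ be finite and let $Q_z=\cN(z,\II_n/2)$. Let $M$ be the minimum of $\EE e^{\ip Z{Z'}}$ over all laws on $S$.
\item[(ii)] Alternatively, let $S$ be a finite set of functions from $\mathcal X$ to $[-1,1]$. Let $Q_z$ be the law of $s$ independent pairs $(X_i,\eta_i)$ with $X_i\sim P$, $\eta_i\in\{\pm1\}$ and $\EE[\eta_i\mid X_i]=z(X_i)$. Let $M$ be the minimum of $\EE(1+\ip Z{Z'}/9)^s$ over all laws on $S$.
\end{enumerate}
In both cases there is a function $U\ge0$ with $\int U\,dQ_0=1$ and $\int\log U\,dQ_z\ge\log M$ for all $z\in S$.
\end{lemma}

\begin{proof}
Let $Z$ attain the minimum. Moving a little mass to a point $z\in S$ cannot lower the objective. Hence $\EE e^{\ip Zz}\ge M$ in case (i), and $\EE(1+\ip Zz/9)^s\ge M$ in case (ii).

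\textsc{Case (i).} The function $F(u)=\EE\exp(\sum_iZ_iu_i)$ is entire on $\mathbb C^n$, and $F\ge M$ on $S$. Let $\zeta=(\xi+\mathrm i\xi')/\sqrt2$, where $\xi,\xi'$ are independent standard Gaussian vectors. Then
\[
\EE|F(\zeta)|^2=\EE\exp\Big(\tfrac14\|Z+Z'\|^2-\tfrac14\|Z-Z'\|^2\Big)=M .
\]
Put $U(y)=\EE|F(y+\mathrm i\xi'/\sqrt2)|^2/M$, so that $\int U\,dQ_0=1$. The law of $\zeta$ is invariant under multiplication by $e^{\mathrm i\varphi}$, and $\log|F|$ is subharmonic on every complex line. Averaging over $\varphi$ gives $\EE\log|F(z+\zeta)|\ge\log F(z)$. By Jensen's inequality, for $z\in S$,
\[
\int\log U\,dQ_z\ge\EE\log|F(z+\zeta)|^2-\log M\ge\log M .
\]

\textsc{Case (ii).} First take $s=1$. Let $\omega\sim Q_z$. Let $\omega'$ equal $\omega$ with probability $1/3$, and otherwise be a fresh draw from $Q_0$. Then $\omega'\sim Q_{z/3}$. Write $Au=\frac13u+\frac23\int u\,dQ_0$, so that $\EE[u(\omega')\mid\omega]=Au(\omega)$. We claim that, for functions $f,g$ bounded between positive constants,
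\begin{align}\label{eq:reverse}
\EE\big[f(\omega)^2g(\omega')^2\big]\ge\big(\EE f(\omega)\big)^2\big(\EE g(\omega')\big)^2 .
\end{align}
Normalize $\int g^2dQ_0=1$. Put $x=g-1$ and $v=\int x^2dQ_0=2-2\int g\,dQ_0$. Then $Ag^2=1+(2x+x^2)/3$, and its product with $1+(x^2-2x)/3$ is $1+(2x^2+x^4)/9\ge1$. Since $dQ_z/dQ_0\le2$,
\[
\int\frac{dQ_z}{Ag^2}\le1-\frac23\int x\,dQ_z+\frac23v=1-2\big(\EE g(\omega')-1\big)\le\big(\EE g(\omega')\big)^{-2}.
\]
The Cauchy--Schwarz inequality $(\int f\,dQ_z)^2\le\int f^2Ag^2\,dQ_z\int(Ag^2)^{-1}dQ_z$ now gives \eqref{eq:reverse}.

Inequality \eqref{eq:reverse} extends to $s$ independent coordinates by induction: apply it in the last coordinate, and then to the partial averages of $f$ and $g$. Take $g=dQ/dQ_0$, where $Q=\EE Q_{Z/3}$. Then $\int g^2dQ_0=M$, and $\int g\,dQ_{z/3}\ge M$ for $z\in S$. Put $U=A^{\otimes s}g^2/M$, so that $\int U\,dQ_0=1$. With $f=1/U$, inequality \eqref{eq:reverse} gives $\int U^{-1}dQ_z\le1/M$. Jensen's inequality completes the proof.
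\end{proof}

The second lemma sums over scales. In it, $K$ is a closed subset of a Hilbert space and is star-shaped about $o$.

\begin{lemma}\label{lem:scales}
Let $m$ be any point, and let $\nu\in K$ satisfy $\|\nu-m\|\le2\dist(m,K)$. Let $a\in(0,1]$, $\delta>0$ and $\lambda\ge1$, and set
\[
b=\frac a{36L},\qquad \nu'=o+b(\nu-o),\qquad \delta_j=2^{j/2}\delta .
\]
Let $W$ be finitely supported with mean zero, and let $S_j$ be the set of points $w$ in its support with $h_{\nu',\delta_j}(aw)\ge L\delta_j^2$. Let $\widetilde Q_w$ and $Q_0$ be probability measures. Suppose that for every $j\ge0$ there is $U_j\ge0$ with $\int U_j\,dQ_0=1$ and $\int\log U_j\,d\widetilde Q_w\ge2^{j-1}\lambda$ for all $w\in S_j$. Then
\[
\EE G_m(W)\le\frac{576L^2\delta^2}{a^2}\Big(2+\frac{\KL(\EE\widetilde Q_W\|Q_0)}{\lambda}\Big).
\]
\end{lemma}

\begin{proof}
For $\theta\in K$ we have $\|\theta-\nu\|\le3\|\theta-m\|$. Hence $G_m(w)\le2\ip w{\nu-m}+G'(w)$, where
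\[
G'(w)=\sup_{\theta\in K}\big\{2\ip w{\theta-\nu}-\|\theta-\nu\|^2/9\big\}.
\]
Since $\EE W=0$, it suffices to bound $\EE G'(W)$.

Let $r_j=\delta_j/b$. The map $\theta\mapsto o+b(\theta-o)$ sends $K\cap B(\nu,r_j)$ into $K\cap B(\nu',\delta_j)$. So $h_{\nu',\delta_j}(aw)\ge ab\,h_{\nu,r_j}(w)$, and $w\notin S_j$ implies $h_{\nu,r_j}(w)<r_j^2/36$.

Fix $w$ in the support. Let $J\ge0$ be the least integer such that $w\notin S_j$ for all $j\ge J$. It is finite because $h_{\nu',\delta_j}(aw)\le\delta_j\|w\|$. Points $\theta$ with $r_{j-1}<\|\theta-\nu\|\le r_j$ for some $j>J$ give a negative value in $G'(w)$, since $r_j^2/18=r_{j-1}^2/9$. Therefore
\begin{align}\label{eq:Gprime}
G'(w)\le r_J^2/18=72\cdot2^JL^2\delta^2/a^2 .
\end{align}

Let $U=\frac12+\sum_{j\ge0}2^{-j-2}U_j$, so that $\int U\,dQ_0=1$. If $J\ge1$ then $w\in S_{J-1}$, and
\[
\int\log U\,d\widetilde Q_w\ge2^{J-2}\lambda-(J+1)\log2\ge(2^{J-3}-2)\lambda .
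\]
Here we used $\lambda\ge1$ and $(J+1)\log2\le2^{J-3}+2$. The final bound also holds for $J=0$, because $U\ge1/2$. Thus $2^J\le8(2+\lambda^{-1}\int\log U\,d\widetilde Q_w)$. Substitute this in \eqref{eq:Gprime}, average over $W$, and apply \eqref{eq:dv} with $f=\log U$.
\end{proof}

\subsection{Proofs for the Gaussian model}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Rescale so that $\sigma=1$.

\textsc{Part I: the lower bound.} Let $\eps>0$ satisfy the inequality in the definition of $\eps^\circ_\Delta$. Since $L\ge3$, there are $\nu\in K$ and $Z$ with $\Lambda(Z)\le\eps^2$, $\nu+Z\in K_\Delta$ and $\EE h_{\nu,\eps}(Z)\ge2.9\eps^2$. Use the prior $\mu=\nu+Z/\sqrt2$. It lies in $K_\Delta$, because $K_\Delta$ is convex. Observing $Y$ is equivalent to observing $tZ+B_t$ at $t=1/2$. By \eqref{eq:duncan} and the monotonicity of its integrand,
\[
\EE\big\|\EE[Z/\sqrt2\mid Y]\big\|^2=\tfrac12\EE\big\|\EE[Z\mid Z/2+B_{1/2}]\big\|^2\le2D_1(Z)\le2\eps^2 .
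\]
By Lemma \ref{lem:basic}(i) and $G_\nu\ge2h_{\nu,\eps}-\eps^2$, the Bayes regret is at least $(2.9\sqrt2-3)\eps^2\ge\eps^2$. Hence $R_\Delta\ge(\eps^\circ_\Delta)^2$.

\textsc{Part II: one step.} Fix $\delta>\eps^\circ_\Delta\vee1$ and a finitely supported prior on $K_\Delta$. Put $\kappa=1/(576L^2)$. We claim that for $t\ge0$ and $0<s\le1/2$,
\begin{align}\label{eq:step}
V(t+s)\le(1-\kappa)V(t)+4\delta^2/s .
\end{align}
Condition on the data up to time $t$. Apply Lemma \ref{lem:scales} with $m=m_t$, $W=\mu-m_t$, $a=\sqrt{s/2}$, $\lambda=\delta^2$, $\widetilde Q_w=\cN(aw,\II_n/2)$ and $Q_0=\cN(0,\II_n/2)$. Let $\nu$ be a point of $K$ nearest to $m$. If $K$ is convex, take $o=\nu$. Otherwise let $o$ be any point about which $K$ is star-shaped.

We check that $\nu'+aw\in K_\Delta$ for every $w$ in the support. This is trivial if $\Delta=\infty$. If $K$ is convex, then $\nu'=\nu$, and both $m$ and $m+w$ lie in $K_\Delta$. So $\dist(\nu+w,K)\le2\Delta$, and convexity gives $\dist(\nu+aw,K)\le2a\Delta\le\Delta$.

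Any random vector $Z$ supported on $aS_j$ has $\EE h_{\nu',\delta_j}(Z)\ge L\delta_j^2$. Since $\delta_j>\eps^\circ_\Delta$, it must have $\Lambda(Z)>\delta_j^2=2^j\lambda$. Lemma \ref{lem:witness}(i) therefore supplies the functions $U_j$. When $S_j$ is empty we take $U_j=1$.

The divergence in Lemma \ref{lem:scales} is $D_s(W)$. After time $t$, the increments of the data minus the known drift $m_t$ are $uW$ plus a Brownian motion. So by \eqref{eq:duncan}, the average of $D_s(W)$ over the data up to time $t$ is
\[
\frac12\int_0^s\EE\|m_{t+u}-m_t\|^2du\le\frac s2\big(V(t)-V(t+s)\big).
\]
Averaging the conclusion of Lemma \ref{lem:scales} gives $\kappa V(t)\le4\delta^2/s+V(t)-V(t+s)$, which is \eqref{eq:step}.

\textsc{Part III: iteration.} Let $q=\sqrt{1-\kappa}$. Apply \eqref{eq:step} with $t=q^{k+1}$ and $s=(1-q)q^k$ to get
\[
V(q^k)\le q^2V(q^{k+1})+\frac{4\delta^2}{(1-q)q^k},\qquad k\ge0 .
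\]
Since $V\le V(0)<\infty$, iterating gives $V(1)\le4\delta^2/(1-q)^2\le16\delta^2/\kappa^2$. The prior was arbitrary, so Lemma \ref{lem:basic}(ii) yields the upper bound.

\textsc{Part IV: the last claim.} Let $\nu$ be the midpoint of a unit segment in $K$ with direction $e$. Let $Z=\pm e/L$ with equal probabilities, and let $\eps=L^{-2}$. Then $\nu+Z\in K$, $\Lambda(Z)=\log\cosh(L^{-2})\le\eps^2$, and $h_{\nu,\eps}(Z)\ge\eps/L=L\eps^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adapt}]
By adding and subtracting independent noise, split $Y$ into two independent observations of $\mu$, each with variance $2\sigma^2$. For $0\le j\le\lceil\log_2n\rceil$ let
\[
M_j=\{\mu:R_{\dist(\mu,K)}(\sigma)\le2^j\sigma^2\}.
\]
The last of these sets is $\RR^n$. Each finite subset of $M_j$ lies in some $K_\Delta$ with $R_\Delta(\sigma)\le2^j\sigma^2$. By Lemma \ref{lem:basic}(ii) and (iii), there is an estimator $\tilde\mu_j$, based on the first observation, with regret at most $2^{j+1}\sigma^2$ on $M_j$.

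For fixed vectors $f_j$, prior weights $\pi_j$ of total mass at most one, and Gaussian noise of variance $\tau^2$, exponential weighting has risk at most $\min_j\{\|f_j-\mu\|^2+4\tau^2\log(1/\pi_j)\}$ \citep{leung2006,dalalyan2008}. Apply this to the $\tilde\mu_j$, using the second observation and $\pi_j=2^{-j-1}$. On $M_j$ the regret is at most
\[
2^{j+1}\sigma^2+8(j+1)\sigma^2\log2\le8\cdot2^j\sigma^2 .
\]
Take the least $j$ with $\mu\in M_j$. Averaging over the added noise removes the randomization without increasing the risk.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:twothirds}]
Let $\rho=R_0(\sigma')$, $T=\sigma'^{-2}$ and $a=(\sigma^2T/12)^{1/3}$. Since $2\cdot12^{1/3}<5$, it suffices to show that $R_\infty(\sigma)\ge a\rho/2$. If $a\le1$, this follows from $R_\infty(\sigma)\ge R_0(\sigma)\ge\rho$.

Otherwise put $u=1/(12a)$ and $t=(1-u)T$, so that $T-t=a^2/\sigma^2$. Choose a finitely supported prior on $K$ with $V(T)\ge(1-u)\rho$. Lemma \ref{lem:basic}(iii) gives $V(t)\le\rho/(1-u)\le(1+2u)\rho$. Hence $V(t)-V(T)\le3u\rho$.

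Condition on the data up to time $t$, let $W=\mu-m_t$, and consider the new prior $m_t+aW$. Observing it at noise level $\sigma$ is equivalent to continuing the original observation until time $T$. Also $G_{m_t}(aW)\ge(2a-1)\|W\|^2$, because $m_t+W\in K$. By Lemma \ref{lem:basic}(i), the Bayes regret of the new prior, averaged over the conditioning, is at least
\[
(2a-1)V(t)-a^2\big(V(t)-V(T)\big)\ge a(1-u)\rho-3a^2u\rho\ge a\rho/2 .\qedhere
\]
\end{proof}

\subsection{Proof for random design}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Write $Q_z^s$ for the law of $s$ pairs in Lemma \ref{lem:witness}(ii). Let $Z$ be finitely supported with $\|Z\|_\infty\le1$, and let $\tilde m_i$ be its posterior mean after $i$ pairs. A sign with mean $x$ has divergence between $x^2/2$ and $x^2$ from a uniform sign. The chain rule therefore gives
\begin{align}\label{eq:chain}
\frac12\sum_{i=0}^{s-1}\EE\|\tilde m_i\|^2\le\KL(\EE Q^s_Z\|Q^s_0)\le\sum_{i=0}^{s-1}\EE\|\tilde m_i\|^2 .
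\end{align}
The terms of the sum are non-decreasing in $i$.

\textsc{Part I: the lower bound.} Suppose $\|Z\|_\infty\le1$, $\Lambda(\sqrt NZ)\le N\eps^2$ and $\EE h_{\nu,\eps}(Z)\ge2.9\eps^2$. Let $Y=\nu(X)+\eta$, where $\eta$ is a sign with conditional mean $Z(X)/\sqrt2$. Then $|Y|\le2$ and $\mu=\nu+Z/\sqrt2$. Apply \eqref{eq:chain} to $Z/\sqrt2$ with $s=2N$, and bound the divergence by $\log(1+\chi^2)$. This gives
\[
\frac N2\EE\|\tilde m_N\|^2\le\log\EE\big(1+\ip Z{Z'}/2\big)^{2N}\le\Lambda(\sqrt NZ)\le N\eps^2 .
\]
As in the Gaussian case, the Bayes regret is $\EE G_\nu(Z/\sqrt2)-\EE\|\tilde m_N\|^2\ge(2.9\sqrt2-3)\eps^2\ge\eps^2$.

\textsc{Part II: one step.} Unbiased random rounding does not change $\mu$, so we may assume $Y\in\{\pm2\}$. The model is then indexed by $\mu$, and its densities with respect to the model with $\mu=0$ are bounded. Estimators with values in $[-2,2]$ form a weakly compact convex set, on which the regret is convex and norm-continuous. So the proof of Lemma \ref{lem:basic}(ii) applies, and it suffices to bound the Bayes regret of a finitely supported prior.

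Let $m_k$ be the posterior mean after $k$ observations, and let $V(k)=\EE G_{m_k}(\mu-m_k)\le4$. Fix $\delta>\eps_N\vee N^{-1/2}$, and put $\lambda=N\delta^2$ and $\kappa=1/(5760L^2)$. We claim that for $k\ge0$ and $1\le s\le N$,
\begin{align}\label{eq:step2}
V(k+s)\le(1-\kappa)V(k)+32\lambda/s .
\end{align}
Condition on the first $k$ observations, and let $W=\mu-m_k$, so that $\|W\|_\infty\le4$. Replace each of the next $s$ responses by a random sign with mean $(Y_i-m_k(X_i))/4$. Given $W=w$, the resulting pairs have law $\widetilde Q_w=Q^s_{w/4}$. Apply Lemma \ref{lem:scales} with $m=m_k$, $a^2=s/(160N)$ and $Q_0=Q_0^s$. A suitable $\nu$ exists because $K$ is closed.

To obtain $U_j$, take two independent draws $W_1,W_2$ from any law on $S_j$, and put $x=\ip{W_1}{W_2}/16\in[-1,1]$. Since $\|aW_1\|_\infty\le1$ and $\delta_j>\eps_N$,
\[
\EE e^{sx/10}=\exp\Lambda(\sqrt NaW_1)>e^{2^j\lambda}.
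\]
For $x\ge0$ we have $(1+x/9)^s\ge e^{sx/10}$, and for $x<0$ we have $e^{sx/10}\le1$. Hence
\[
\EE(1+x/9)^s\ge e^{2^j\lambda}-1\ge e^{2^{j-1}\lambda}.
\]
Lemma \ref{lem:witness}(ii), applied to $S_j/4$, supplies $U_j$.

The signs are a randomization of the observations. So by \eqref{eq:chain} and Jensen's inequality, the average of $\KL(\EE\widetilde Q_W\|Q_0)$ over the first $k$ observations is at most
\[
\frac s{16}\EE\|m_{k+s}-m_k\|^2=\frac s{16}\big(V(k)-V(k+s)\big).
\]
Lemma \ref{lem:scales} now gives $\kappa V(k)\le32\lambda/s+V(k)-V(k+s)$, which is \eqref{eq:step2}.

\textsc{Part III: iteration.} We show by induction that $V(k)\le256\lambda/(\kappa^2k)$ for $1\le k\le N$. For $k\le4/\kappa$ this follows from $V\le4$ and $\lambda\ge1$. For larger $k$, let $s=\lceil\kappa k/4\rceil\le\kappa k/2$. By \eqref{eq:step2} and $(1-\kappa)/(1-\kappa/2)\le1-\kappa/2$,
\[
V(k)\le(1-\kappa)V(k-s)+\frac{32\lambda}s\le\frac\lambda k\Big[\Big(1-\frac\kappa2\Big)\frac{256}{\kappa^2}+\frac{128}\kappa\Big]=\frac{256\lambda}{\kappa^2k}.
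\]
Taking $k=N$ gives $V(N)\le256\delta^2/\kappa^2$.
\end{proof}

\section{Proofs for Section \ref{sec:examples}}

\begin{proof}[Proof of Lemma \ref{lem:qco}]
\textsc{Upper bounds.} For $s\in(0,1]^n$ consider the estimator with coordinates $s_iY_i$. Convexity of the square gives
\[
(1-s_i)^2\mu_i^2\le(1-s_i)\mu_i^2\le(\mu_i-\theta_i)^2+(1/s_i-1)\theta_i^2 .
\]
Taking $\theta=\Pi_K\mu$, the regret is at most $\max_{\theta\in K}\sum_i[s_i^2+(1/s_i-1)\theta_i^2]$. The sum is convex in $s$ and affine in $(\theta_i^2)$, which ranges over a compact convex set. So the infimum over $s$ and the maximum can be exchanged. Choosing $s_i=1\wedge|\theta_i|^{2/3}$ gives $R_\infty\le2\Psi_{4/3}$.

Next, $K-\nu\subset2K$ and $4\xi_i\theta_i\le s_i\xi_i^2+4\theta_i^2/s_i$. Hence $\Gamma\le\max_{\theta\in K}\sum_i[s_i+4(1/s_i-1)\theta_i^2]$. The same exchange, with $s_i=1\wedge2|\theta_i|$, gives $\Gamma\le4\Psi_1$.

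\textsc{Lower bounds.} For $\theta\in K$, the set $K$ contains the box with half-sides $|\theta_i|$. So $G_0(z)\ge\sum_i(2t_i|z_i|-t_i^2)$ whenever $0\le t_i\le|\theta_i|$. With $t_i=1\wedge|\theta_i|$ this gives $\Gamma\ge\Psi_1/2$, and Theorem \ref{thm:proper} yields $\Rls\asymp\Psi_1$.

Now take $t_i=(1\wedge|\theta_i|)/8$, and independent priors $\mu_i\sim\cN(0,\tau_i^2)$ with $\tau_i=t_i^{1/3}/2$. By Lemma \ref{lem:basic}(i), the Bayes regret is at least
\[
\sum_i\Big(2\sqrt{2/\pi}\,t_i\tau_i-t_i^2-\tau_i^4\Big)\ge\Big(\sqrt{2/\pi}-\frac14-\frac1{16}\Big)\sum_it_i^{4/3}.
\]
Hence $R_\infty\ge\Psi_{4/3}/40$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:quad}]
Apply \eqref{eq:dv} to the laws of $Z+\xi$ and $\xi$, with $f(y)=u(\|\Pi y\|^2-M)$ and $0<u\le1/4$. The divergence is at most $\lambda$ by \eqref{eq:duncan}, and $\log\EE e^{f(\xi)}\le2u^2M$. So $\EE\|\Pi Z\|^2\le\lambda/u+2uM$. Take $u=\frac14\wedge\sqrt{\lambda/(2M)}$.
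\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sym}]
Write $\Theta(z)=\sum_i(e^{z_i^2}-1)$ and $h=h_{0,\sqrt\lambda}$.

\textsc{Lower bound.} Let $\Theta(z)\le\sqrt{n\lambda}$, and let $Z$ be a uniformly random signed permutation of $z$. Then $h(Z)=h(z)$. Put $u_i=e^{z_i^2}-1$. Applying the Cauchy--Schwarz inequality to the power series gives $\cosh(z_iz_j)\le1+u_iu_j$. Let $e_k(u)$ be the $k$th elementary symmetric polynomial, and let $\pi$ be a uniform permutation. By Maclaurin's inequality,
\[
e^{\Lambda(Z)}\le\EE\prod_i(1+u_iu_{\pi(i)})=\sum_k\frac{e_k(u)^2}{\binom nk}\le\Big(1+\frac{\Theta(z)^2}{n^2}\Big)^n\le e^\lambda .
\]

\textsc{Upper bound.} Since $K-\nu\subset2K$, we have $h_{\nu,\sqrt\lambda}\le2h$. Let $\Lambda(Z)\le\lambda$. We claim that for all $a\ge0$,
\begin{align}\label{eq:tail}
\sum_i\EE Z_i^2\one\{|Z_i|\ge a\}\lesssim\lambda+\sqrt{n\lambda}\,e^{-a^2/32}.
\end{align}
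For $a\le4$ this follows from Lemma \ref{lem:quad}. For $a>4$ let $\phi(y)=(|y|-a/2)_+^2$, which is even and convex. Then $\EE\phi(x+\xi_1)-\EE\phi(\xi_1)$ is nonnegative for all $x$, and it is at least $x^2/4-1\ge3x^2/16$ when $|x|\ge a$. For $0<u\le1/8$,
\[
\log\EE e^{u(\phi(\xi_1)-\EE\phi(\xi_1))}\le\frac{u^2}2\EE\big[\xi_1^4e^{\xi_1^2/8}\one\{|\xi_1|\ge a/2\}\big]\lesssim u^2e^{-a^2/16}.
\]
By \eqref{eq:dv} with $f(y)=u\sum_i(\phi(y_i)-\EE\phi(\xi_1))$, the left side of \eqref{eq:tail} is $\lesssim\lambda/u+une^{-a^2/16}$. Optimizing over $u$ proves \eqref{eq:tail}.

Let $A^2=16\log(n/\lambda)$. Write $Z=Z^{\mathrm b}+Z^{\mathrm s}$, where $Z^{\mathrm b}$ keeps the coordinates with $|Z_i|\ge A$. By \eqref{eq:tail}, $\EE\|Z^{\mathrm b}\|^2\lesssim\lambda$, and so $\EE h(Z^{\mathrm b})\lesssim\lambda$. Group the remaining coordinates by the integer part $k$ of $Z_i^2$. Using $e^x-1\le xe^x$ and \eqref{eq:tail},
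\[
\EE\Theta(Z^{\mathrm s}/8)\lesssim\sum_{0\le k<A^2}e^{k/64}\sqrt{n\lambda}\,e^{-k/32}\lesssim\sqrt{n\lambda}.
\]
Since $\Theta$ is convex and vanishes at $0$, every $z$ satisfies $h(z)\le\omega(\lambda)(1+\Theta(z)/\sqrt{n\lambda})$. Hence $\EE h(Z^{\mathrm s})\lesssim\omega(\lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lp}]
Let $p'=p/(p-1)>2$ and $\rho=r^{2p/(p+1)}n^{(p-1)/(p+1)}\ge1$. Take $L=3\vee2C$, with $C$ as in Lemma \ref{lem:sym}.

Since $|x|^{p'}\lesssim_pe^{x^2}-1$, H\"older's inequality gives $\omega(\lambda)\lesssim_pr(n\lambda)^{1/(2p')}$. Suppose that $\lambda\in[1,n]$ satisfies $\sup_\nu\hw_{\nu,\infty}(\sqrt\lambda)\ge L\lambda$. Then $\omega(\lambda)\ge\lambda$, and so $\lambda\lesssim_p\rho$. Also $(\eps^\circ_\infty)^2\le R_\infty\le n$.

Conversely, let $k=\lfloor\sqrt{n\lambda}\rfloor$. On $k$ coordinates take $z_i=\sqrt{\log2}$ and $\theta_i=rk^{-1/p}\wedge\sqrt{\lambda/k}$, and set the other coordinates to zero. This gives $\omega(\lambda)\gtrsim rk^{1/p'}\wedge\sqrt{\lambda k}$. So $\omega(\lambda)\ge L\lambda$ whenever $1\le\lambda\le c(n\wedge\rho)$ for a small constant $c$. As $K$ contains a unit segment, Theorem \ref{thm:main} gives $R_\infty\asymp_pn\wedge\rho$.

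For the LSE, $\Gamma\le n\wedge2r\EE\|\xi\|_{p'}\lesssim_pn\wedge rn^{1/p'}$. The set $K$ contains the cube with half-side $rn^{-1/p}$, which gives the matching lower bound as in the proof of Lemma \ref{lem:qco}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:holder}]
Constants in this proof may depend on $D$ and $\beta$.

\textsc{Upper bound.} Let $\Pi_\ell$ average over the $M_\ell=2^{\ell D}$ dyadic cubes of side $2^{-\ell}$. Let $\lambda=N\eps^2\ge1$, and let $Z$ satisfy $\|Z\|_\infty\le1$ and $\Lambda(\sqrt NZ)\le\lambda$. Choose $\ell_0$ with $\lambda\le M_{\ell_0}<2^D\lambda$. Lemma \ref{lem:quad}, applied to $\sqrt NZ$ in a finite-dimensional subspace, gives
\[
\EE\|\Pi_\ell Z\|\lesssim1\wedge\eps(M_\ell/\lambda)^{1/4},\qquad \ell\ge\ell_0 .
\]
For $f,\nu\in K$ and $g=f-\nu$ we have $\|(\Pi_{\ell+1}-\Pi_\ell)g\|\le2M_\ell^{-\alpha}$, and
\[
\ip Zg=\ip{\Pi_{\ell_0}Z}{g}+\sum_{\ell\ge\ell_0}\ip{\Pi_{\ell+1}Z}{(\Pi_{\ell+1}-\Pi_\ell)g}.
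\]
Therefore
\[
\hw^{(N)}_\nu(\eps)\lesssim\eps^2+\sum_{\ell\ge\ell_0}M_\ell^{-\alpha}\big(1\wedge\eps(M_\ell/\lambda)^{1/4}\big)
\lesssim\eps^2+\begin{cases}\eps(N\eps^2)^{-\alpha},&\alpha>1/4,\\ (\eps^2/N)^\alpha,&\alpha<1/4.\end{cases}
\]
Take $L\ge3$ to be at least twice the implied constant. Then $\eps_N^2$ is at most a constant times the stated rate, and Theorem \ref{thm:random} applies.

\textsc{Lower bound.} Divide $[0,1]^D$ into $M$ equal cubes $I_i$, and let $\phi_i(x)=\frac12\dist_\infty(x,I_i^c)^\beta$. Every sum $\sum_i\pm\phi_i$ lies in $K$ and is bounded by $M^{-\alpha}$. Also $\sum_i\int\phi_i=c_0M^{-\alpha}$ for a constant $c_0>0$. Let $Z$ equal $\pm t$ on each cube, with independent uniform signs and $t\le1$. Then $\Lambda(\sqrt NZ)\le N^2t^4/(2M)$, and $h_{0,\eps}(Z)\ge c_0tM^{-\alpha}$ whenever $\eps\ge M^{-\alpha}$. So $\eps_N^2\ge c_0tM^{-\alpha}/L$, provided that
\[
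\frac{LM^{-\alpha}}{c_0}\le t\le1\qquad\text{and}\qquad t^3\le\frac{2c_0M^{1-\alpha}}{LN}.
\]
If $\alpha>1/4$, take $t=LM^{-\alpha}/c_0$ and let $M^{1+2\alpha}$ be a large constant multiple of $N$. If $\alpha<1/4$, take $t=1$ and let $M^{1-\alpha}$ be a large constant multiple of $N$. These choices give the two rates.
\end{proof}

\end{document}
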